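# An Effective Finiteness Theorem for Elliptic Calabi-Yau Threefolds

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

We work over $\mathbf C$ and use the terminology of Gross [9]. A *minimal Calabi-Yau threefold* is a projective threefold with $\mathbf Q$-factorial terminal singularities, $K\sim0$ and $h^1(\mathcal O)=h^2(\mathcal O)=0$. A *Calabi-Yau threefold* is any threefold birational to a minimal one. An elliptic fibration $f:X\to S$ need not have a section. Its *index* $\operatorname{ind}(f)$ is the least degree of a rational multisection.

Gross proved that elliptic Calabi-Yau threefolds with rational base lie birationally in finitely many families. Filipazzi, Hacon and Svaldi [6] removed the word "birationally", and Engel, Filipazzi, Greer, Mauri and Svaldi [5] extended the birational statement to all dimensions. These proofs give no numerical bound. Explicit bounds are known for the Picard number of the base [2] and for the Mordell-Weil rank [8], but these do not measure how far $X$ is from its jacobian. The index does. Examples of index up to five are constructed in [12] and [17].

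We prove the following effective form of Gross's theorem.

**Theorem 0.1.** *Let $f:X\to S$ be an elliptic fibration with $X$ a Calabi-Yau threefold. Then*
$$\operatorname{ind}(f)<2^{400}.$$
*If $S$ is rational, then $f$ is birationally equivalent to the projection $(u_1,u_2,u_3,u_4)\mapsto(u_1,u_2)$ of a hypersurface of degree at most $2^{810}$ in $\mathbf A^4$.*

Nothing is assumed about the singularities of the base, the fibre types or the multiple fibres. Resolving these hypersurfaces in families recovers [9, Theorem 0.1].

The large constant comes from a single class of fibrations over $\mathbf P^2$, which we call *planar* (Definition 1.3). Outside that class, and for its simplest members, we do much better.

**Theorem 0.2.** *In Theorem 0.1, let $S$ be rational.*

*a) If $S$ has a birational ruling over whose general member $X$ is birational to a K3 surface, then $\operatorname{ind}(f)<2^{45}$.*

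*b) If $f$ is not planar, then $\operatorname{ind}(f)<2^{67}$.*

*c) Suppose $f$ is planar, its minimal model over $\mathbf P^2$ is non-singular of Picard number two, and the Weierstrass model of its jacobian has reduced discriminant and only ordinary double points. Then $\operatorname{ind}(f)<13000$.*

I do not expect these constants to be sharp, and the largest possible index remains undetermined.

The proof has two independent parts. In §2 we treat pencils of K3 surfaces. We sum Kudla's Green function [13] over the lattice of vanishing cycles and over its dual, and the Kudla-Millson forms [14] cancel by Poisson summation. This is an inequality version of the modularity of Noether-Lefschetz numbers [15]. Comparing degrees with multiplicities in this way is in the spirit of [1].

In §3 we treat planar fibrations by regarding the multiples of $X$ in the Tate-Shafarevich group as a code. A Chern class inequality shows that almost all words have large weight, and Delsarte's linear programming method, in the form given in [16], bounds the size of such a code. Hindry and Silverman [11] used a similar averaging for Mordell-Weil groups. For generic fibrations, relations close to our weight formula, Proposition 3.3, appear in the work of Pioline and Schimannek [17].

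## §1. Generalities and a Reduction.

Let $K=\mathbf C(S)$, let $E$ be the jacobian of the generic fibre of $f$, and let $\alpha\in H^1(K,E)$ be the class of that fibre. The order of $\alpha$ is the *period* $\operatorname{per}(f)$. Write $X_k\to S$ for a model of $k\alpha$. There is an étale map of degree $k^2$ from the generic fibre of $X$ to that of $X_k$. Hence
$$\operatorname{per}(f)\le\operatorname{ind}(f)\le k^2\operatorname{ind}(X_k/S),\qquad \operatorname{ind}(f)\le\operatorname{per}(f)^2.\tag{1.1}$$

We recall how multiplicities are computed (see [10]). Off the singular and multiple fibres, $\alpha$ is represented by a cocycle with values in $\mathbf V\otimes\mathbf Q/\mathbf Z$, where $\mathbf V$ is the first homology of the fibres. The multiplicity along a curve $C$ is the order of the value of this cocycle on a meridian of $C$, taken in the coinvariants of the meridian. That value is invariant under monodromy along $C$. So it vanishes in the additive case, has order at most two in the non-split multiplicative case, and is a torsion section over $C$ in the case of good reduction.

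**Lemma 1.1.** *If a finite group $G$ acts on a lattice $M$ of rank $n$, then $H^1(G,M)=\pi_0((M_{\mathbf R}/M)^G)$ has order at most $2^n$.*

Proof: Since $H^1(G,M^G)=0$, we may replace $M$ by $M/M^G$ and assume $M^G=0$. Let $M'\supset M$ be the lattice of points fixed modulo $M$. Take the open Voronoi cell of $M$ for an invariant metric. It is $G$-stable and injects into $M_{\mathbf R}/M$, so it contains no non-zero point of $M'$. Minkowski's theorem gives $[M':M]\le2^n$. •

A *$(4,6)$-point* of a Weierstrass model $y^2=x^3+ax+b$ is a point of the base where $a$ and $b$ have multiplicities at least $4$ and $6$.

**Theorem 1.2** (Gross). *An elliptic Calabi-Yau threefold has an equidimensional minimal model $\bar X\to\bar S$ with no multiple fibres over curves. The surface $\bar S$ has Du Val singularities, and on its smooth locus the minimal Weierstrass model of the jacobian has line bundle $-K_{\bar S}$. Either $\bar S$ is rational or its minimal resolution is an Enriques surface.*

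*In the rational case the jacobian is Calabi-Yau, and there is a birational morphism $\bar S\to\bar S'$ such that, over the minimal resolution $\tilde S'$ of $\bar S'$, the jacobian has a minimal Weierstrass model with $a\in H^0(-4K)$, $b\in H^0(-6K)$. One of the following holds.*

*(i) $\bar S'=\mathbf P^2$. If there is no $(4,6)$-point, then also $\bar S=\mathbf P^2$.*

*(ii) $\bar S'$ is ruled, with singularities on at most four fibres, and there is a birational morphism $\tilde S'\to F_e$, $e\le12$, respecting the rulings.*

*(iii) $\bar S'$ is a Gorenstein del Pezzo surface with singularities $A_{k_i}$, $\sum k_i\le8$, and there is a birational morphism $\tilde S'\to F_2$. The multiplicities of $X$ along the curves over an $A_k$ point divide $k+1$.*

Proof: See [9], Theorems 0.2 and 2.9 and Propositions 2.2, 2.3, 3.3 and 3.5, with their proofs. In (i), the minimal model of the jacobian lies over a smooth surface dominating $\bar S$, on which the Weierstrass bundle is $-K$. If this surface is not $\mathbf P^2$, it dominates the blow-up of a point, and that point is a $(4,6)$-point. The last claim of (iii) follows from the equations $\sum\gamma_iE_i\cdot E_l=0$ in the proof of [9, 3.3], whose determinant is $\pm(k+1)$. •

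**Definition 1.3.** The fibration $f$ is *planar* if we can take $\bar S=\mathbf P^2$ in Theorem 1.2, with no $(4,6)$-point.

**Lemma 1.4.** *In case (i), let $e$ be the exceptional curve of the blow-up of a $(4,6)$-point $s$. The jacobian over a general line through $s$ is birational to a K3 surface, and the multiplicity of $X$ along $e$ is at most $1404$.*

Proof: Over such a line $\chi(\mathcal O)\le2$, and equality holds because the jacobian is not uniruled.

Suppose $e$ is multiple. It is then not of additive type. So in affine coordinates $(t,z)$ at $s$, with $t=0$ a general line, either $a(0,z)$ has order $4$ or $b(0,z)$ has order $6$. Replace $z$ by $z-z_0(t)$, where $z=z_0(t)$ is the branch of $\partial_z^3a=0$, respectively of $\partial_z^5b=0$. Write $a=\sum a_i(t)z^i$ and $b=\sum b_i(t)z^i$, and put, in lowest terms,
$$\frac qp=\min\Big\{\frac{\operatorname{ord}a_i}{4-i}\ (i<4),\ \ \frac{\operatorname{ord}b_i}{6-i}\ (i<6)\Big\}\ge1.$$
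This is finite because the model is minimal. Bézout's theorem gives $q\le13\cdot18=234$.

Let $D$ be the exceptional curve of the blow-up with weights $(p,q)$. Over the extension $\mathbf C(v)$ of $\mathbf C(D)$, where $v=z/t^{q/p}$, the fibration on $D$ is given by polynomials $\bar a(v),\bar b(v)$ of degrees at most $4$ and $6$. One of them has full degree and no subleading term. So a $(4,6)$-point could only be at $v=0$, which the choice of $q/p$ excludes.

Thus either we have a rational elliptic surface, whose torsion sections have order at most $6$, or $(\bar a,\bar b)=(-3g^2,2g^3)$ with $g$ a quadratic with distinct roots, and the reduction is non-split. In both cases the multiplicity $m_D$ along $D$ is at most $6$.

On $U=\{0<|z|<\epsilon,\ |t|^{q/p}<\epsilon|z|\}$ the pair $(a/z^4,b/z^6)$ is close to a non-zero constant. If $e$ has good reduction, $\mathbf V$ is constant on $U$. Otherwise $\mathbf V$ has a constant rank one quotient by the vanishing cycle. As no curve in $U$ is multiple, $\alpha$ gives a homomorphism from $\pi_1(U)=\mathbf Z$ to $(\mathbf Q/\mathbf Z)^2$, respectively to $\mathbf Q/\mathbf Z$. The meridian of $e$ generates $\pi_1(U)$, and that of $D$ is $q$ times the generator. So the multiplicity along $e$ divides $qm_D\le1404$. •

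**Proposition 1.5.** *If $S$ is rational and $f$ is not planar, there are an integer $m<2^{11}$ and a birational ruling of $S$ over whose general member $X_m$ is birational to a K3 surface.*

Proof: In case (ii) take $m=1$, and in case (iii) take $m=\prod(k_i+1)\le2^8$. In case (i) use Lemma 1.4. Over a general member of the ruling, $X_m$ then has $\chi(\mathcal O)=2$ and no multiple fibres. •

## §2. Pencils of K3 Surfaces.

**Proposition 2.1.** *Let $X$ be a smooth projective threefold with $h^{2,0}=0$ and $p_g\le1$. Let $f:X\to S$ be an elliptic fibration and $S\to\mathbf P^1$ a ruling, such that the general fibre of $X\to\mathbf P^1$ is birational to a K3 surface. Then $\operatorname{ind}(f)<2^{45}$.*

We first turn this into a statement about lattices. Over an open set $C\subset\mathbf P^1$ we have a smooth family of elliptic K3 surfaces. Let $H$ be the second cohomology of one of them and $F$ the class of its elliptic fibre. Then $\Lambda=F^\perp/F$ is even and unimodular of signature $(2,18)$. Let $\Gamma$ be the monodromy group, and let $L\subset\Lambda$ be generated by all $(\gamma-1)\Lambda$, $\gamma\in\Gamma$. I claim that
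$$\operatorname{ind}(f)\le|\pi_0((\Lambda_{\mathbf R}/\Lambda)^\Gamma)|=|(\Lambda/L)_{tors}|.\tag{2.1}$$

The equality is Pontryagin duality. For the inequality, choose an invariant $A\in H_{\mathbf Q}$ and any $h\in H$, both of degree $1$ on $F$. Then $A-h$ is a fixed point of $\Lambda_{\mathbf R}/\Lambda$. If its component has order $k$, some $h'\in kh+F^\perp$ is invariant modulo $F$. Since $\Gamma$ preserves $h'^2$ and $h'\cdot F\ne0$, the class $h'$ is invariant. It is a Hodge class, by the invariant cycle theorem and $h^{2,0}(X)=0$. It comes from a divisor over $\mathbf C(t)$ by Tsen's theorem, and this divisor has degree $k$ on $F$.

If the period map is constant, $\Gamma$ acts on $\Lambda$ through a finite group and Lemma 1.1 applies. So assume it is not constant, and let $\Omega$ be the period vector. Put
$$N=\{v\in\Lambda:(v,\Omega)\equiv0\},\qquad T=N^\perp,\qquad r=\operatorname{rank}T\ge3.$$
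Then $N$ is negative definite. The lattice $T$ has no invariants, by the theorem of the fixed part and the irreducibility of its very general Hodge structure. Thus $T\cap L$ has finite index in $T$. Lemma 1.1, applied to $N=(\Lambda/T)^\vee$, gives
$$|(\Lambda/L)_{tors}|\le2^{20-r}\,[T:T\cap L].\tag{2.2}$$

Write $dd^c=\frac i{2\pi}\partial\bar\partial$ and $\omega=-dd^c\log(\Omega,\bar\Omega)$. For a puncture $P$ of $C$ with local monodromy $\gamma$, let $w_P$ be the rank of $\gamma-1$ on $T$. Then
$$\int_C\omega\le2,\qquad\sum_Pw_P\ge2r.\tag{2.3}$$
For the first inequality, the direct image of $K_{X/\mathbf P^1}$ has degree at most $2$ because $p_g\le1$, and its Hodge metric has positive curvature current [7]. For the second, $\sum w_P-2r=h^1(\mathbf P^1,j_*T_{\mathbf Q})$, where $j:C\to\mathbf P^1$ is the inclusion.

At each point of the universal cover of $C$, write $v=v_++v_-$, with $v_+$ the projection to the positive plane defined by $\Omega$. Put
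$$R(v)=(v_+,v_+)=\frac{2|(v,\Omega)|^2}{(\Omega,\bar\Omega)},\qquad|v|_s^2=(1+s)R(v)-(v,v)\quad(s>0).$$
These are Euclidean norms, and $|\cdot|=|\cdot|_1$ is the Hodge norm. Call a lattice $M\subset\Lambda_{\mathbf R}$, of any rank, *split* if $M\cap T_{\mathbf R}$ and $M\cap N_{\mathbf R}$ span $M_{\mathbf R}$. With $\rho_s(M)=\sum_{v\in M}e^{-\pi|v|_s^2}$, define
$$\theta_s(M)=\frac{\rho_s(M)}{\rho_s(M\cap N_{\mathbf R})},\qquad\delta_s(M)=\frac{\rho_s(\operatorname{pr}_NM)}{\rho_s(M\cap N_{\mathbf R})\operatorname{covol}_s(M\cap T_{\mathbf R})}.$$

**Lemma 2.2.** *Let $M$ be split, and let $M^*\subset M_{\mathbf R}$ be its Euclidean dual.*

*a) $\theta_s(M)\ge\delta_s(M)$ and $\delta_1(M)\delta_1(M^*)=1$.*

*b) If $M\subset M'$, then $\theta_s(M)\le\theta_s(M')$.*

*c) If $\psi=\psi_T\oplus\psi_N$ is injective on $M_{\mathbf R}$, $\|\psi_N\|\le1$, and $\psi_T$ multiplies volumes by $c$, then $\delta_1(\psi M)\ge\delta_1(M)/c$.*

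Proof: Poisson summation gives $\rho(M)=\rho(M^*)/\operatorname{covol}(M)$ and
$$\delta(M)=\frac{\rho(M^*\cap N_{\mathbf R})}{\operatorname{covol}(M)\,\rho(M\cap N_{\mathbf R})}.$$
This proves a). Regev and Stephens-Davidowitz [18, §4] show that, for a Euclidean lattice $Q$, the ratio $\rho(Q+x)/\rho(Q)$ does not decrease when $Q$ is enlarged or the norm is decreased. (Lattices of lower rank are limits of lattices of full rank.) Expanding $\theta$ and $\delta$ over the cosets of $Q=M\cap N_{\mathbf R}$ gives b) and c). •

Now put
$$\varepsilon=4/r,\qquad u=2(1+\varepsilon)^2,\qquad\tilde L=\{v_T/u+v_N/2:v\in L\},\qquad\eta=\delta_1(\tilde L).$$
The number $\eta$ does not depend on the point of $C$, and $\delta_1(\Lambda)=1$. Our aim is to show that $\eta\ge1$. For $M=\Lambda$ or $\tilde L$, define a function on $C$ by
$$\Xi_M=\int_1^\infty\big(\theta_s(M)-1\big)\frac{ds}{1+s}+\int_0^1\Big(\theta_s(M)-\frac{\delta_1(M)}s\Big)\frac{ds}{1+s}.$$
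Both integrands are non-negative, since $\delta_s(M)=\delta_1(M)/s$. For a puncture $P$ with local coordinate $q$, let
$$\nu_P=\liminf_{q\to0}\frac{\Xi_\Lambda+\Xi_{\tilde L}}{\log|q|^{-2}}.$$

**Lemma 2.3.** $\sum_P\nu_P\le2(3+\eta)$.

Proof: When $(v,\Omega)\not\equiv0$, put $g(v)=\int_1^\infty e^{-\pi|v|_s^2}\frac{ds}{1+s}$. At a given point, normalize $\Omega$ so that $(\Omega,\bar\Omega)=1$ and $(\Omega',\bar\Omega)=0$. Let $Z_v$ be the zero divisor of $(v,\Omega)$. From $dd^c\log R(v)=\omega+Z_v$ we get
$$dd^cg(v)=\varphi(v)-e^{\pi(v,v)}Z_v,\qquad\varphi(v)=e^{-\pi|v|^2}\big(4\pi|(v,\Omega')|^2-|\Omega'|^2\big)\tfrac i{2\pi}dt\wedge d\bar t.$$
As a function of $v$, the form $\varphi$ is a sum of Hermite functions of degree two. So its Fourier transform is $-\varphi$. For $v\in N_{\mathbf R}$ we have $\varphi(v)=-e^{-\pi|v|^2}\omega$.

Let $M^\vee\subset M_{\mathbf R}$ be the dual of $M$ for the bilinear form. Applying Poisson summation and $s\mapsto1/s$ to the integral over $(0,1)$ gives
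$$\rho(M\cap N_{\mathbf R})\,\Xi_M=\sum_{v\in M\setminus N_{\mathbf R}}g(v)+\frac1{\operatorname{covol}M}\sum_{v\in M^\vee\setminus N_{\mathbf R}}g(v).$$
The corresponding sums of $\varphi$ over all of $M$ and $M^\vee$ cancel, again by Poisson summation. Only the omitted terms in $N_{\mathbf R}$ remain, so $dd^c\Xi_M\le(1+\delta_1(M))\omega$.

Hence $\Xi=\Xi_\Lambda+\Xi_{\tilde L}$ satisfies $dd^c\Xi\le(3+\eta)\omega$ on $C$. As $\Xi\ge0$, a local potential of $(3+\eta)\omega$ minus $\Xi$ is bounded above near $P$. It therefore extends subharmonically, with mass at least $\nu_P$ at $P$. The total mass of $(3+\eta)\omega-dd^c\Xi$ on $\mathbf P^1$ is at most $2(3+\eta)$, by (2.3). •

**Lemma 2.4.** *For $\gamma\in\Gamma$ let $U=(\gamma-1)T_{\mathbf R}$ and $w=\dim U$. Let $D$ be the product of the non-zero singular values of $\gamma-1$ on $T_{\mathbf R}$ for the Hodge norm. Let $J_s$ be the ratio of the volume forms of $|\cdot|_s$ and $|\cdot|_1$ on $U$. Then*
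$$\theta_s(\Lambda)+\theta_s(\tilde L)\ge\frac2{J_s}\sqrt{u^w/D}.$$

Proof: Let $M$ be the saturation of $(\gamma-1)\Lambda$ in $\Lambda$. By Lemma 2.2, $\theta_s(\Lambda)\ge\delta_1(M)/J_s$.

Since $\Lambda$ is unimodular and the Hodge norm is self-dual, $\Lambda/\ker(\gamma-1)$ with its quotient norm is isometric to $M^*$. The map $(\gamma-1)/u\oplus(\gamma-1)/2$ embeds it in $\tilde L$, and the second component has norm at most $1$. So Lemma 2.2 gives $\theta_s(\tilde L)\ge u^w/(D\,\delta_1(M)J_s)$. Now add the two estimates and apply the arithmetic-geometric mean inequality. •

**Lemma 2.5.** *If $\eta\le1$, then $\nu_P\ge\varepsilon w_P$ for every puncture $P$.*

Proof: Let $\gamma=\gamma_{ss}e^n$ be the local monodromy on $T$, with $w=w_P>0$. Let $m\le66$ be the largest order of an eigenvalue. Put $z=\frac1{2\pi i}\log q$, with bounded real part, and $Y=\operatorname{Im}z$. By the nilpotent orbit theorem [19] we may write
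$$\Omega=e^{zn}\sum_\mu q^{c_\mu}a_\mu(q).$$
Here $a_\mu$ is holomorphic with values in the $\mu$-eigenspace of $\gamma_{ss}$. There is an eigenvalue $\zeta$ with $a_\zeta(0)\ne0$, and $c_\mu\in[0,1)$ is defined by $e^{2\pi ic_\mu}=\mu/\zeta$. Up to an exponentially small error, $(\Omega,\bar\Omega)$ is a polynomial $h(Y)$ of degree at most $2$. Because $h^{2,0}=1$, the eigenspaces with $\mu\ne\zeta,\bar\zeta$ are negative definite and killed by $n$, and $n$ has rank $0$ or $2$.

*Case 1: $\zeta\ne1$ or $n=0$.* If $\zeta=1$, then $R(v)=O(|q|^{2/m})|v|^2$ on $U$, so $J_s=1+O(s|q|^{2/m})$ for $s\ge1$. If $\zeta\neq1$, the same estimate for $R$ holds on $U^\perp=\ker(\gamma-1)$, so $J_s=s+O(|q|^{2/m})$ for $s\le1$. In both cases $U$ and $U^\perp$ become orthogonal for the Hodge norm. Hence
$$D\to|\det(\gamma-1|U)|\le2^{w-\phi(m)}\Phi_m(1),$$
where $\Phi_m$ is the cyclotomic polynomial. Integrate Lemma 2.4 over $1\le s\ll|q|^{-2/m}$, respectively over $|q|^{2/m}\ll s\le1$. This gives
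$$\nu_P\ge\frac2m\big(\kappa_m(1+\varepsilon)^w-1\big),\qquad\kappa_m^2=2^{\phi(m)}/\Phi_m(1).$$
For $m=2$ the right side is at least $\varepsilon w$. For $3\le m\le66$ one checks that $\kappa_m\ge m^2/(4(m-1))$. Moreover $w\ge2$, so $(1+\varepsilon)^w\ge y^2$ with $y=1+\varepsilon w/2$. Therefore
$$\nu_P-\varepsilon w\ge\frac m{2(m-1)}\Big(y-\frac{2(m-1)}m\Big)^2\ge0.$$

*Case 2: $\zeta=1$ and $n\ne0$.* Write $n(v)=(v,e)x-(v,x)e$ with $(e,e)=(e,x)=0$. The two non-zero singular values of $n$ both equal the area $|e\wedge x|$. Along the nilpotent orbit we have $h'=2i(n\Omega,\bar\Omega)$ and $h''=-4(n^2\Omega,\bar\Omega)$. Computing the Gram determinant gives
$$|e\wedge x|_s^2=(1+s)^2\Big(\frac{h'}{2h}\Big)^2-(1+s)\frac{h''}{2h}.$$
So $Y|e\wedge x|_s$ tends to $l(s)=(1+s)/2$ if $\deg h=1$, and to $l(s)=\sqrt{s(1+s)}$ if $\deg h=2$. In both cases $\int_0^\infty\frac{ds}{(1+s)l(s)}=2$.

The space $U$ is the sum of $\langle e,x\rangle$ and the eigenspaces with $\mu\ne1$, on which $R\to0$. So $DJ_s^2\le(2^{w-2}+o(1))|e\wedge x|_s^2$. Since $\log|q|^{-2}=4\pi Y$, Lemma 2.4 and Fatou's lemma give
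$$\nu_P\ge\tfrac2\pi(1+\varepsilon)^w\ge\tfrac2\pi(1+\varepsilon w/2)^2\ge\varepsilon w.\quad\bullet$$

*Proof of Proposition 2.1:* If $\eta<1$, then Lemma 2.5 and (2.3) give $\sum\nu_P\ge8$, contradicting Lemma 2.3. So $\eta\ge1$.

We have $\operatorname{pr}_NL\subset N^\vee$, and $N$ and $T$ have the same covolume. Poisson summation on $N^\vee$ therefore gives
$$1\le\eta\le\frac{u^r\,2^{20-r}}{[T:T\cap L]}\sum_{v\in N}e^{-4\pi|v|^2}.$$
As $N$ is even of rank at most $17$, a packing argument bounds the last sum by $1+\sum_{j\ge1}(2\sqrt j+1)^{17}e^{-8\pi j}<1.01$. By (2.1) and (2.2),
$$\operatorname{ind}(f)\le1.01\cdot2^{40-r}(1+4/r)^{2r}<2^{45}\qquad(3\le r\le20).\quad\bullet$$

*Proof of Theorem 0.2 a), b):* Part a) is a case of Proposition 2.1. For b), take $m$ as in Proposition 1.5. Since $X$ dominates $X_m$, a smooth model of $X_m$ has $h^{2,0}=0$ and $p_g\le1$. Now apply Proposition 2.1 and (1.1). •

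## §3. Tate-Shafarevich Groups over the Plane.

In this section $f$ is planar. Let $W\to\mathbf P^2$ be the Weierstrass model of its jacobian, and $\Sigma$ the discriminant, of degree $36$. Let $G\subset W$ be the group scheme of smooth points of fibres.

Along each component of $\Sigma$, the order of the component group is at most the multiplicity of $\Sigma$. Integers with sum at most $36$ have least common multiple at most $13860$. So all these groups are killed by some $k_0\le13860$.

**Lemma 3.1.** *The class $60\alpha$ is trivial étale locally at every point of $\mathbf P^2$, and $\operatorname{ind}(f)\le13860\operatorname{per}(f)$.*

Proof: Let $Y$ be the part of $\bar X$ over a general line through a given point. It is an integral Gorenstein surface with $K_Y=f^*\mathcal O(1)$. On the minimal resolution of its normalization, the canonical class is $f^*\mathcal O(1)$ minus an effective divisor. On the other hand, $W$ remains minimal on the line. So by Kodaira's formula the same class is $f^*\mathcal O(1)$ plus an effective divisor.

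Both divisors therefore vanish. Thus $Y$ has Du Val singularities, and its resolution is relatively minimal without multiple fibres. A component of the fibre over our point then has multiplicity at most $6$. A transversal to it in $\bar X$ is a local multisection of that degree. This proves the first claim.

A $K$-point of $\operatorname{Pic}^{\operatorname{per}(f)}$ of the generic fibre has an obstruction in $\operatorname{Br}(K)$ to coming from a divisor, and the obstruction dies in $\mathbf C(X)$. Its residue along a curve therefore dies in the field of constants of a fibre component of multiplicity one. The degree of that field is at most the order of the component group. So some integer at most $13860$ kills all residues. It then kills the obstruction, because $\operatorname{Br}(\mathbf P^2)=0$. •

Fix a multiple $\alpha'$ of $\alpha$ which is everywhere locally trivial, and a divisor $A$ of degree $d>0$ on the corresponding curve over $K$. Choose rational sections $o_i$ over finitely many étale charts covering $\mathbf P^2$. Put $x_i=(A-do_i)/d$, a rational multiple of a rational section of $W$. Outside a finite set $Z\subset\mathbf P^2$, the sections $k_0(o_i-o_j)$ and $k_0dx_i$ lie in $G$. We enlarge $Z$ to contain the singular points of $\Sigma_{red}$.

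For $k\in k_0\mathbf Z$, glue copies of $W$ by the translations $k(o_i-o_j)$. This gives a model $W_k\to\mathbf P^2-Z$ of $k\alpha'$ with integral fibres. If $\sigma$ is the zero section, the local classes $\sigma+kx_i$ glue to a relative $\mathbf Q$-divisor class $\Theta$ of degree one. For $m$ sufficiently divisible, $m\Theta$ is represented by a line bundle, since $\operatorname{Br}(\mathbf P^2-Z)=0$. Its direct image extends to a vector bundle $V_m$ of rank $m$ on $\mathbf P^2$. We shall compute
$$c(V_m)=ch_2(V_m)-c_1(V_m)^2/2m$$
from local data, and then bound it from above.

Fix a general pencil of lines, with parameter $t$. For $s\in Z$, the surface in $W$ over the line $t=0$ through $s$ has at most a Du Val point over $s$. Let $\mathsf R$ be its root system, possibly empty, with Weyl group $\mathsf W$. Its versal deformation space is $\mathfrak h/\mathsf W$, where $\mathfrak h=\mathsf R\otimes\mathbf C$. Over $\mathfrak h$ there is a simultaneous resolution for each Weyl chamber [20].

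After a base change $t=\tau^e$, the pencil lifts to an arc $\psi(\tau)$ in $\mathfrak h$. Put
$$\mathsf R_0=\{\beta\in\mathsf R:\beta\cdot\psi\equiv0\},\qquad\mathfrak h_0=\mathsf R_0^\perp,\qquad n_\beta=\operatorname{ord}_t(\beta\cdot\psi)\in\mathbf Q_{>0}\quad(\beta\notin\mathsf R_0).$$
Choose a chart $i$ at $s$. The degrees of $x_i$ on the exceptional curves of the simultaneous resolution define a rational vector $\xi\in\mathfrak h$. It lies in $\mathfrak h_0$, because $k_0dx_i$ avoids the singular points for $\tau\ne0$. It is fixed by the monodromy of $\psi$, because $x_i$ is defined before the base change. Define the *weight* of $k$ by
$$\operatorname{wt}(k)=\sum_{s\in Z}\ \sum_{\beta>0,\ \beta\notin\mathsf R_0}n_\beta\,B(k\beta\cdot\xi),\qquad B(y)=\{y\}^2(1-\{y\})^2.$$

A *wall* at $s$ is a hyperplane $H=\beta^\perp\cap\mathfrak h_0$ with $\beta\notin\mathsf R_0$. The roots vanishing on $H$ have exactly one irreducible component $\mathsf R_H$ not contained in $\mathsf R_0$. For a suitable choice of simple roots, $\mathsf R_H\cap\mathsf R_0$ is obtained by deleting one simple root $\beta_H$. Let $\varpi_H$ be the dual fundamental weight and $h_H$ the Coxeter number of $\mathsf R_H$. Put $n_H=n_{\beta_H}$ and $y_H=\beta_H\cdot\xi$.

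**Lemma 3.2.** *Summing over all walls at all points of $Z$, we have $\sum h_Hn_H\le612$.*

Proof: Replace $(a,b)$ by $(a+\epsilon a_1,b+\epsilon b_1)$ with $a_1,b_1$ general. For small $\epsilon\ne0$ the threefold is smooth, of Euler number $-540$. The general surface of the pencil has Euler number $36$, and the base curve is elliptic. So the Milnor numbers of the critical points of the pencil add up to $72+540=612$.

Let $\mathsf D=\prod_{\beta\in\mathsf R}\beta$ be the discriminant on $\mathfrak h/\mathsf W$, and $\kappa(t,\epsilon)$ the classifying map at $s$. The multiplicity of $\mathsf D$ at a point is the sum of the Milnor numbers of the corresponding surface. So is its order along any arc whose total space is smooth.

Hence, with $r_0=\operatorname{rank}\mathsf R_0$, we have $\mathsf D(\kappa(t,\epsilon))=\epsilon^{r_0}\mathsf D_1(t,\epsilon)$ and $\mathsf D_1(t,0)\not\equiv0$. The critical points which converge to the fibre over $s$ contribute $\operatorname{ord}_t\mathsf D_1(t,0)$ to the total of $612$. The function $\mathsf D_1(t,0)$ is a holomorphic combination of the derivatives of order $r_0$ of $\mathsf D$, evaluated along $\psi$. So it suffices to show that each such derivative, pulled back to $\mathfrak h_0$, vanishes to order at least $h_H$ along $H$.

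Near a general point of $H$, the function $\mathsf D$ is a unit times the product of the discriminants of $\mathsf R_H$ and of some components of $\mathsf R_0$. In a term that is non-zero on $\mathfrak h_0$, each of the latter factors absorbs as many derivatives as its rank. This leaves at most $r-1$ derivatives for the discriminant of $\mathsf R_H$, where $r=\operatorname{rank}\mathsf R_H$. That discriminant is weighted homogeneous of degree $rh_H$ in variables of weight at most $h_H$. So what remains has degree at least $h_H$. •

**Proposition 3.3.** *For $k\in k_0\mathbf Z$, and $m\to\infty$ through sufficiently divisible integers,*
$$c(V_m)=\frac{m^3}{24}\big(9-\operatorname{wt}(k)\big)+O(m^2).$$

Proof: *Step 1: a universal formula.* Let $\mathcal H$ be the Hilbert scheme of linearly normal genus one curves of degree $m$ in $\mathbf P^{m-1}$ which are integral or of type $I_2$. It is smooth. The class $c(V)$ of the tautological bundle lies in $H^4_{PGL_m}(\mathcal H,\mathbf Q)$.

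The smooth curves have finite stabilizers and coarse quotient $\mathbf A^1$. The irreducible nodal curves form one orbit, with finite stabilizer. By the Gysin sequence, $H^4$ is therefore spanned by the classes of the remaining orbits. These are closed, of codimension two: the cuspidal orbit, and the orbits $O_j$ of $I_2$ curves of bidegree $(j,m-j)$, $j\le m/2$.

Each of their stabilizers contains a $\mathbf G_m$. On it, $c(V)$ restricts to $\frac12\sum(w_i-\bar w)^2$, where the $w_i$ are the weights of $V$ and $\bar w$ is their mean. The weights are as follows.

- At the cuspidal curve, $V$ has weights $0,2,3,\dots,m$. The Hodge class $\lambda$ has weight $\pm1$, and the normal weights have product $24$.
- On $O_j$, the bundle $V$ has weights $i(m-j)$ for $0\le i\le j$ and $ij$ for $0<i<m-j$. The class $\lambda$ has weight $0$, and the normal weights are $m$ and $-m$.

The normal Euler classes are non-zero, so these restrictions determine $c(V)$. For fixed ratios $j/m$ we find
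$$c(V)=\Big(\frac{m^3}{24}+O(m^2)\Big)\lambda^2-\sum_j\Big(\frac{m^3}{24}B(j/m)+O(m^2)\Big)[O_j].\tag{3.1}$$

*Step 2: extension over $Z$.* Blow up the base point of the pencil, and make a finite base change in $t$ such that all the arcs $\psi$ are defined. This gives a smooth ruled surface $\mathcal S\to\mathbf P^2$. Near a point over $s$ use coordinates $(\tau,z)$.

Enlarge the Weierstrass family by adding to $a$ and $b$ arbitrary small polynomials in $z$ of a fixed large degree, and pull back to $\mathfrak h$. We get a smooth germ $Q$, containing the $\tau$-disc and submersive over $\mathfrak h$, and a Weierstrass family $\mathcal W$ over $Q\times\{z\}$. Its simultaneous resolutions $\mathcal Y$ are isomorphic to it in codimension one.

Since the fibres are curves, the class $\Theta=\sigma+kx_i$ extends from the $\tau$-disc to $\mathcal Y$. For the same reason every vector of the root lattice is the vector of degrees of a rational section of $\mathcal W$. Translation by that section is an automorphism in codimension one, and it adds the vector to $k\xi$. So, after a translation and a change of Weyl chamber, we may assume that $k\xi$ lies in the closed fundamental alcove. This says that $\Theta$ is nef on the central Kodaira fibre of $\mathcal Y$.

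Then $m\Theta$ is relatively generated and has no higher direct image. So the relative Proj of its ring of sections is a flat family of polarized curves. Near the punctured $(\tau,z)$-bidisc this family is $\mathcal W$, because $\Theta$ is already ample there. We have thus extended $W_k$ to a flat polarized family over $\mathcal S$. Its direct image is the pull-back of $V_m$, and $\lambda$ is the pull-back of $\mathcal O(3)$, since this holds off a finite set.

*Step 3: perturbation.* As in [3], move the $\tau$-disc slightly in $Q$, into general position. For $\beta\notin\mathsf R_0$ it then meets the divisor $\beta=0$ transversally in $\operatorname{ord}_\tau(\beta\cdot\psi)$ general points. Over each of these, $\mathcal Y$ has a single reducible fibre. It is of type $I_2$, since type $III$ imposes a further condition.

If $k\beta\cdot\xi\in\mathbf Z$, in particular if $\beta\in\mathsf R_0$, one component is contracted and the polarized fibre is integral. Otherwise the polarized fibre lies in $O_j$ with $j/m\equiv\pm k\beta\cdot\xi\pmod1$. The intersection with $O_j$ is transverse, because the family is locally the small resolution of an ordinary double point.

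Cut off the perturbation by a smooth function on the bidisc. The fibres stay integral on the transition region, and the topological types of $V_m$ and $\lambda$ do not change. We now have a continuous family over $\mathcal S$ of curves in $\mathcal H$. Evaluate (3.1) on it and divide by the degree of $\mathcal S\to\mathbf P^2$. •

**Proposition 3.4.** *Let $k\in k_0\mathbf Z$. If $k\alpha'$ has order $o\ge2$ over the geometric generic line of the pencil, then*
$$\operatorname{wt}(k)\ge9-12/o^2.$$

Proof: Let $Y$ be the minimal resolution of $W_k$ over a very general line $\ell$ of the pencil, and $F$ its fibre. Then $K_Y=F$. Add a multiple of $F$ to $\Theta$ so that $\Theta^2=0$.

An irreducible horizontal curve $C$ has degree $n=C\cdot F\ge o$, and $C^2\ge-2-n$ by adjunction. The Hodge index theorem gives $(C-n\Theta)^2\le0$, so $\Theta\cdot C\ge C^2/2n\ge-1$. Hence $\Theta+F/o$ is nef, and it is also big.

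Write $V_m|_\ell=\bigoplus\mathcal O(b_i)$ in this normalization. The class $m\Theta-b_iF$ is effective, and intersecting it with $\Theta+F/o$ gives $b_i\le m/o$. Kawamata-Viehweg vanishing gives $b_i\ge-m/o-3$.

For large $j$ we have, as in [4],
$$\chi(V_m(j))=h^0(V_m(j))\le\sum_{i\le j}h^0(V_m|_\ell(i))=\chi\Big(\bigoplus\mathcal O_{\mathbf P^2}(b_i+j)\Big).$$
The two bundles have the same rank and $c_1$. So $c(V_m)\le\frac12\sum b_i^2\le m^3/2o^2+O(m^2)$. Now compare with Proposition 3.3. •

**Lemma 3.5.** *The multiples of $\alpha$ which are trivial over the geometric generic line of the pencil form a group $A_0$ of order at most $2^{29}$.*

Proof: A generator of $A_0$ defines a minimal elliptic surface over $\mathbf C(t)$ with $\chi(\mathcal O)=3$, which geometrically has a section. Its geometric Picard group is a lattice of rank at most $h^{1,1}=30$, and the degree on a fibre maps it onto $\mathbf Z$. Lemma 1.1, applied to the kernel, gives a Galois invariant class of positive degree at most $2^{29}$. By Tsen's theorem it comes from a divisor. Now use (1.1). •

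**Proposition 3.6.** *If $f$ is planar, then $\operatorname{ind}(f)<2^{400}$.*

Proof: Take $\alpha'=60\alpha$. We have $B(y)\le\pi^{-2}\sin^2\pi y$, and $\sin^2\pi ly\le l^2\sin^2\pi y$ for $l\in\mathbf Z$. On $\mathfrak h_0$ a root $\beta\in\mathsf R_H$ equals $(\beta\cdot\varpi_H)\beta_H$. Also $\sum_{\beta>0}(\beta\cdot\varpi_H)^2=h_H|\varpi_H|^2$.

A fundamental weight has $|\varpi|^2\le h/4$ in type $A$, at most $n-2$ in type $D_n$, and at most $6,12,30$ in types $E_6,E_7,E_8$. In every case $|\varpi|^2\le(h+1)^2/18$. Hence
$$\operatorname{wt}(k_0j)\le g(j):=\sum_Hh_Hn_H\frac{(h_H+1)^2}{18\pi^2}\sin^2(\pi jk_0y_H).$$

The monodromy of $\psi$ permutes the walls at $s$, preserving $h_H$ and $\pm y_H$. If $y_H\ne0$, no power of the monodromy changes the sign of $\beta_H|_{\mathfrak h_0}$, because it fixes $\xi$. The product of the conjugates of $\beta_H\cdot\psi$ is then single-valued in $t$. So the $n_H$ in such an orbit add up to at least $1$.

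Choose one wall from each of these orbits. By Lemma 3.2 their Coxeter numbers have sum at most $612$, and hence product at most $3^{204}$. Define, with the product over the chosen walls,
$$p(j)=\prod_H\big|u_{h_H}(jk_0y_H)\big|^2,\qquad u_h(y)=\sqrt{\tfrac2{h+1}}\sum_{l=1}^h\sin\Big(\frac{\pi l}{h+1}\Big)e^{2\pi ily}.$$
Let $\mathbf E$ denote the mean over $j$. The mean of an exponential sum with non-negative coefficients is at least its constant term. So $\mathbf Ep\ge1$. By Cauchy-Schwarz, $p\le\prod h_H\le3^{204}$.

The function $(\cos2\pi y-\cos\frac\pi{h+1})\,u_h(y)$ also has non-negative coefficients. Therefore
$$\mathbf E\big(p\sin^2(\pi jk_0y_H)\big)\le\sin^2\Big(\frac\pi{2(h_H+1)}\Big)\mathbf Ep\le\frac{\pi^2}{4(h_H+1)^2}\,\mathbf Ep.$$
With Lemma 3.2 this gives $\mathbf E(pg)\le\frac{612}{72}\mathbf Ep=8.5\,\mathbf Ep$.

Call $j$ *bad* if $60jk_0\alpha'\in A_0$. If $j$ is not bad, Proposition 3.4 applies with $o\ge7$ and gives $g(j)>8.75$. So the bad $j$ carry at least the fraction $1-8.5/8.75=1/35$ of $\mathbf Ep$. Their density is therefore at least $1/(35\cdot3^{204})$.

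By Lemma 3.5, their density is at most $60\cdot2^{29}$ divided by the order of $k_0\alpha'$. Combining this with Lemma 3.1,
$$\operatorname{ind}(f)\le13860^2\cdot60^2\cdot35\cdot2^{29}\cdot3^{204}<2^{397}.\quad\bullet$$

*Proof of Theorem 0.2 c):* Let $W$ have $M$ double points. At each of them $\mathsf R=A_1$ and $n_\beta=1$, and at the other points of $Z$ the root system is empty. All fibre components have multiplicity one and all component groups along curves are trivial. The proof of Lemma 3.1 then shows that we may take $\alpha'=\alpha$ and $k_0=1$, and that $n=\operatorname{per}(f)$ equals $\operatorname{ind}(f)$. The weight is $\operatorname{wt}(k)=\sum_{i=1}^MB(ky_i)$.

Locally over $\mathbf P^2$, the threefold $\bar X$ differs from a small resolution of $W$ by flops. So its Euler number is $2M-540$. This equals $4-2h^{2,1}(\bar X)$, so $M\le272$.

Next, $A_0=0$. The local monodromies of the pencil on $W$ are trivial or are reflections in vanishing cycles. If one of them acted non-trivially on the geometric generic Picard group, its vanishing cycle would be a vector of norm $2$ in the Mordell-Weil lattice. But all fibres are irreducible, so that lattice has minimal norm at least $2\chi(\mathcal O)=6$. Thus the Galois group acts trivially on the torsion-free Mordell-Weil group, and the $H^1$ which contains $A_0$ vanishes.

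Put $\phi(k)=272/30-\operatorname{wt}(k)$. By Proposition 3.4, if $k\alpha$ has order $o$, then
$$\phi(k)\le\tfrac1{15}+\min(9,12/o^2).$$
The function $\frac1{30}-B(y)=\frac3{\pi^4}\sum_{l\ge1}l^{-4}\cos2\pi ly$ has non-negative coefficients and mean square $1/2100$. Hence $\mathbf E\phi\ge0$, $\mathbf E\phi^3\ge0$, and
$$\mathbf E\phi^2\ge\frac M{2100}+\frac{(272-M)^2}{900}\ge\frac{272}{2100}.$$
The polynomial $P(x)=(x-0.1)(x+0.36)^2=x^3+0.62x^2+0.0576x-0.01296$ therefore satisfies $\mathbf EP(\phi)>0.067$.

On the other hand, $P(\phi(k))\le0$ if $o>18$. Summing over the elements of each order $o\le18$, with $\varphi$ Euler's function, gives
$$n\,\mathbf EP(\phi)\le\sum_{o=1}^{18}\varphi(o)\,P\big(\tfrac1{15}+\min(9,12/o^2)\big)<850.$$
So $n<850/0.067<13000$. •

## §4. Proof of the Main Theorem.

*Proof of Theorem 0.1:* If $S$ is rational, the bound on the index follows from Theorem 0.2 b) and Proposition 3.6.

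Otherwise $\bar S$ is an Enriques surface with Du Val points, so $a$ and $b$ are sections of trivial bundles. The jacobian is then constant on the canonical double cover $\hat U$ of the complement of a finite set in $\bar S$. There are no multiple fibres over curves, so the pull-back of $\alpha$ comes from $\operatorname{Hom}(H_1(\hat U),(\mathbf Q/\mathbf Z)^2)$.

Up to finitely many points, $\hat U$ is the complement in a K3 surface of $(-2)$-curves spanning a root lattice of rank at most $19$. The order of $H_1(\hat U)$ is the index of this lattice in its saturation, which is at most $2^{19/2}$. Hence $\operatorname{per}(f)\le2^{11}$, and $\operatorname{ind}(f)\le2^{22}$ by (1.1).

It remains to construct the hypersurface when $S$ is rational. Push $a$ and $b$ down from $\tilde S'$ to $\mathbf P^2$ or $F_e$. On a standard affine chart, sections of $-jK$ are polynomials of degree at most $j\max(e+2,4)$. So $\deg a\le56$ and $\deg b\le84$.

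The multiple curves in this chart have total degree at most $64$. There are none in case (i) of Theorem 1.2. In case (ii) they lie on four lines. In case (iii) there are at most eight, and each lies in a member of the base point free system $|-2K_{\tilde S'}|$.

Compose the map $X\dashrightarrow X_{\operatorname{per}(f)}$ to the jacobian with the two coordinates of the chart and the Weierstrass coordinate $x$. After resolving, we obtain a generically finite morphism $\pi:\tilde X\to\mathbf P^3$ of degree $N=2\operatorname{per}(f)^2<2^{801}$. Its branch divisor lies in the union of the plane at infinity, the surface $x^3+ax+b=0$, and the cylinders over the discriminant and the multiple curves. So the branch divisor has degree at most $1+84+168+64=317$.

By Grauert-Riemenschneider and Kawamata-Viehweg vanishing, $\pi_*\omega_{\tilde X}(4)$ is $0$-regular, hence globally generated. So the ratio $\phi$ of two general sections of $K_{\tilde X}+4\pi^*\mathcal O(1)$ generates $\mathbf C(X)$ over $\mathbf C(\mathbf P^3)$. On the curve over a general line, this bundle has degree $2g-2+2N$, which is at most $317N$ by Riemann-Hurwitz.

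The image of $(\pi,\phi)$ in $\mathbf P^3\times\mathbf P^1$ is therefore a hypersurface birational to $X$, of bidegree at most $(317N,N)$. Its affine equation has degree at most $318N<2^{810}$, and $f$ is given by the first two coordinates. •
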